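# Radiation damping at a singular threshold for quadratic Klein–Gordon equations in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small energy solutions of quadratic Klein–Gordon equations with a rapidly decaying potential scatter to free waves in dimensions two and three, without the standard assumption that the edge of the continuous spectrum is regular. Threshold eigenvalues and resonances of every type are allowed, together with internal modes of frequency above half the mass. We impose a Fermi Golden Rule on the internal modes and on those threshold states that have no monopole term. For every compactly supported radial potential we verify this condition for all sufficiently large masses outside a discrete set.

The main difficulty is that a threshold state need not be square integrable, and its linear evolution may decay only logarithmically. We isolate it by localization in time frequency and deduce its nonlinear damping from the boundedness of the radiated energy.

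## 1. Introduction

### 1.1. The model

Let $n\in\{2,3\}$, $m>0$, and $H=-\Delta+V$. We study real solutions of

$$
\partial_t^2u+(H+m^2)u=a(x)u^2+\beta u^3,\qquad (t,x)\in\mathbb R\times\mathbb R^n. \tag{1.1}
$$

Here $V$ is real and $\langle x\rangle^KV\in L^\infty$ for every $K$. The coefficients are real, with $a=a_\infty+a_0$, $a_\infty$ and $\beta$ constant, and $a_0$ Schwartz. Equations of this form describe perturbations of static solutions of scalar field models.

The operator $H$ has finitely many negative eigenvalues and no positive ones. We assume

$$
\inf\sigma(H)>-\tfrac34m^2. \tag{1.2}
$$

For a given potential, this holds once the mass is large enough.

### 1.2. Internal modes and threshold states

Let $\Lambda\subset(m/2,m]$ consist of $m$ and of all $\omega\in(0,m)$ for which $\omega^2-m^2$ is an eigenvalue of $H$. Define the finite-dimensional complex spaces

$$
E_\omega=\ker_{L^2}(H+m^2-\omega^2)\quad(\omega<m),\qquad
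E_m=\{\psi\in H^2_{\rm loc}: H\psi=0,\ |\psi|\lesssim\langle x\rangle^{1-n}\}.
$$

For $n=3$, the space $E_m$ consists of the zero energy eigenfunctions. For $n=2$ it also contains the p-wave resonances, which decay like $|x|^{-1}$ and are not in $L^2$.

In addition, $H$ may have an s-wave resonance. This is a zero energy solution asymptotic to $|x|^{-1}$ when $n=3$, or to a nonzero constant when $n=2$. No condition will be imposed on it. Our nondegeneracy hypothesis is the following.

**(FGR)** *For every $\omega\in\Lambda$ and every nonzero $\psi\in E_\omega$, the equation $(H+m^2-4\omega^2)w=a\psi^2$ has no solution $w\in L^2(\mathbb R^n)$.*

Thus the second harmonic of each state must radiate. For a simple internal mode this is the usual Fermi Golden Rule.

### 1.3. Main result

**Theorem 1.1.** *Assume (1.2) and (FGR). There is $\varepsilon_0>0$ such that, whenever $\|(u,\partial_tu)(0)\|_{H^1\times L^2}\le\varepsilon\le\varepsilon_0$, the solution of (1.1) is global and*

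$$
\|u\|_{L^4(\mathbb R^{1+n})}\lesssim\varepsilon^{1/2}. \tag{1.3}
$$

*There are finite energy solutions $u_\pm$ of $(\partial_t^2-\Delta+m^2)u_\pm=0$ such that*

$$
\lim_{t\to\pm\infty}\|(u-u_\pm,\partial_tu-\partial_tu_\pm)(t)\|_{H^1\times L^2}=0. \tag{1.4}
$$

*If all the spaces $E_\omega$ are trivial, then (1.3) holds with $\varepsilon$ in place of $\varepsilon^{1/2}$.*

For radial potentials we obtain a statement with no spectral hypothesis at zero and no Fermi Golden Rule hypothesis.

**Corollary 1.2.** *Let $V$ be bounded, radial and compactly supported, let $a\equiv1$, and set $m_V=(-\frac43\inf\sigma(H))^{1/2}$. Then (1.3) and (1.4) hold for every mass $m>m_V$ outside a discrete subset of $(m_V,\infty)$. The data need not be radial.*

**Remark 1.3.** The corollary covers $V=-j^2\mathbf 1_{|x|<1}$ on $\mathbb R^2$, where $j$ is the first zero of the Bessel function $J_0$. This potential has p-wave resonances. It also covers $V=-\pi^2\mathbf 1_{|x|<1}$ on $\mathbb R^3$, which has a zero eigenvalue. We do not treat internal modes with $\omega\le m/2$, and we do not obtain pointwise decay rates.

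### 1.4. References

The nonlinear instability of bound states goes back to Sigal [Si], and their radiation damping for the cubic equation in three dimensions to Soffer and Weinstein [SW]. Bambusi and Cuccagna [BC] proved energy space scattering in three dimensions with any finite number of internal modes, for nonlinearities vanishing to third order. Léger and Pusateri [LP] treated the quadratic equation in three dimensions with weighted data. In two dimensions, Lührmann, Palacios, Pusateri, Schlag and Shahshahani [LPPSS] handled the quadratic system governing equivariant perturbations of a vortex, and Fan [F] treated the cubic equation.

All of these works use that the threshold is neither an eigenvalue nor a resonance. See, for instance, hypothesis (H2) in [BC] and (V2) in [F]. Threshold resonances have been studied in nonlinear problems on the line, as in [LS]. We know of no earlier scattering theorem for (1.1) in two or three dimensions that allows a threshold eigenvalue or a p-wave resonance.

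The linear theory explains the obstruction [JK, M, JN]. For the Schrödinger group, an s-wave resonance in three dimensions slows the local decay to $t^{-1/2}$. A p-wave resonance in two dimensions slows it to $1/\log t$, and an eigenfunction does not decay at all. In the last two cases, (1.3) is a nonlinear effect.

Our proof uses several earlier ideas:

- the separation of the solution into good and bad parts, from [LP];
- the flat–sharp decomposition of [LPPSS], in which the nonlocalized interactions are solved for the free equation and the potential is restored by local energy decay (see also [RS]);
- Schottdorf's modulation argument for the free quadratic equation [Sc];
- the principle that the Fermi Golden Rule converts an energy bound into time integrability of the modes [BC, KMM].

The new ingredients are the treatment of the threshold in Section 6 and a form of the Fermi Golden Rule argument that needs no equation for the mode amplitudes.

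### 1.5. Organization of the paper

Section 2 outlines the argument. Section 3 introduces the decomposition and the bootstrap, and Section 4 collects the linear estimates. Sections 5 and 6 estimate the good and bad parts. Section 7 proves the damping estimate, and Section 8 completes the proofs.

### 1.6. Notation and conventions

We rescale to $m=1$ and put $L=\partial_t^2-\Delta+1$ and $\langle D\rangle=(1-\Delta)^{1/2}$. The retarded inverse is

$$
L^{-1}G(t)=\int_{-\infty}^t\frac{\sin((t-t')\langle D\rangle)}{\langle D\rangle}G(t')\,dt'.
$$

Mixed norms have the time norm outside, and $\|\cdot\|_p$ is the space-time $L^p$ norm. We write $L^{2,\sigma}=\langle x\rangle^{-\sigma}L^2$ and $\mathcal H=L^{2,-4}$.

A hat denotes the Fourier transform, with kernel $e^{-it\tau-ix\cdot\xi}$, in the variables indicated. We identify multipliers with their symbols, and set

$$
s=\tau-1,\qquad k(\tau)=\sqrt{\tau^2-1}\quad(\tau>1).
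$$

Fix an even cutoff $\varphi_0$ that equals one on $[-1,1]$ and is supported in $[-2,2]$. Put $\varphi=\varphi_0-\varphi_0(2\,\cdot)$. The operators $P_N$, $N=1,2,4,\dots$, are the inhomogeneous Littlewood–Paley projections.

We use two elementary facts repeatedly.

**(M)** Suppose an operator-valued symbol in $\tau$ is supported in an interval of length $r$, and its $j$th derivative is $O(r^{-j})$ for $j\le2$. Then its kernel has $L^p_t$ norm $O(r^{1-1/p})$.

**(S)** For Hilbert space valued functions, $\|f\|_{L^4_t}\lesssim\||s|^{1/4}\hat f\|_{L^2_\tau}$ and $\||s|^{-1/4}\hat f\|_{L^2_\tau}\lesssim\|f\|_{L^{4/3}_t}$.

## 2. Overview of the Proof of Theorem 1.1

We truncate the solution to a bounded time interval. Its Fourier transform in time then solves a stationary equation, and the truncation costs only $O(\varepsilon)$.

All singularities of the resolvent lie in a band $J$ of time frequencies. By (1.2), we can arrange that $J+J$ is disjoint from $J$. The bad part of the solution has frequencies in $J$, so its square does not force it. The good part satisfies Strichartz and local energy estimates.

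Locally in space, the bad part is close to a function $z(t)$ with values in the sum of the spaces $E_\omega$. Its long spatial tail must also be controlled. Since the truncated solution vanishes for large times, the Fourier transform of its total source vanishes on the mass shell. This permits division by the Klein–Gordon symbol, and it bounds the global $L^4$ norm by the local one.

The same vanishing, near the frequencies $2\omega$, shows that the radiation generated by $az^2$ is $O(\varepsilon)$ up to higher order terms. Condition (FGR) then gives $\|z\|_{L^4}^2\lesssim\varepsilon$.

## 3. Setting up the Analysis

### 3.1. Truncation in time

The nonlinearity is locally Lipschitz from $H^1$ to $L^2$. By (1.2), the conserved energy is coercive near zero. Small solutions are therefore global, and

$$
\sup_t\|(u,\partial_tu)(t)\|_{H^1\times L^2}\lesssim\varepsilon. \tag{3.1}
$$

Let $0\le\chi\le1$ be smooth, with $\chi=0$ for $t\le-1$ and $\chi=1$ for $t\ge0$. For $T\ge0$ put $v=\chi(t)\chi(T-t)u$. Then

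$$
Lv+Vv=F:=av^2+\beta v^3+\mathcal E,\qquad \|\mathcal E\|_{L^1L^2}\lesssim\varepsilon, \tag{3.2}
$$

because $\mathcal E$ is supported in two unit time intervals. Compact support in time gives

$$
v=L^{-1}(F-Vv),\qquad \widehat{(F-Vv)}(\langle\xi\rangle,\xi)=0. \tag{3.3}
$$

All constants below are independent of $T$.

### 3.2. Good–bad decomposition

Let $\omega_*=\min\Lambda$. Fix $0<\delta<10^{-3}$ with $\omega_*>\frac12+4\delta$ and $20\delta<k(2\omega_*)$, and set

$$
J=\{\omega_*-\delta\le|\tau|\le1+\delta^2/8\}.
$$

Then $(J+J)\cap J=\emptyset$. We choose two even cutoffs:

- $\Theta(\tau)$ is supported in $J$ and equals one near $\{\omega_*\le|\tau|\le1\}$.
- $\widetilde\Theta(\tau)$ equals one for $|\tau|\le1+\delta^2/8$ and vanishes for $|\tau|\ge1+\delta^2/4$.

Define

$$
\theta_\pm=\varphi_0\Big(\frac{\tau\mp1}{\delta}\Big),\qquad
p=\varphi_0\Big(\frac{|\xi|}\delta\Big),\qquad
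\Xi=(\theta_++\theta_-)p,\qquad
\mathsf K=\frac{\widetilde\Theta(1-\Xi)}{\langle\xi\rangle^2-\tau^2}.
$$

The numerator of $\mathsf K$ vanishes near the mass shell $|\tau|=\langle\xi\rangle$. Hence $\mathsf K$ is smooth, compactly supported in $\tau$, and of order $-2$ in $\xi$. It gains two derivatives on polynomially weighted spaces. On functions with time frequencies in $J$, it agrees with $(1-\Xi)L^{-1}$.

Put

$$
y=\Theta v,\qquad b_0=\Xi y,\qquad \ell=-\mathsf K(Vy),\qquad b=b_0+\ell,\qquad g=v-b.
$$

We call $b$ the bad part and $g$ the good part. All these functions decay rapidly in time with values in $H^1$.

Let $G=F-ab^2$. Since $b^2$ has time frequencies in $J+J$, we have $\Theta F=\Theta G$. With $y^\flat=L^{-1}\Theta G$, equation (3.3) gives

$$
y=y^\flat-L^{-1}Vy,\qquad y-b=(1-\Xi)y^\flat,\qquad g=(1-\Theta)v+(1-\Xi)y^\flat. \tag{3.4}
$$

### 3.3. Bootstrap setup

Let $\|h\|_{\mathsf V_\pm}$ be the sum of $\|h\|_{L^\infty L^2}$ and the $2$-variation in $L^2$ of $e^{\mp it\langle D\rangle}h(t)$. Define

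$$
\|f\|_S^2=\sum_NN\|P_Nf\|_4^2,\qquad
\|f\|_Z=\|\langle x\rangle^{-2}f\|_{L^2H^1},
$$

$$
\|f\|_X=\sum_\pm\Big(\sum_N\|P_N(\partial_t\pm i\langle D\rangle)f\|_{\mathsf V_\pm}^2\Big)^{1/2},
$$

$$
\|G\|_Y=\sum_\pm\Big(\sum_N\sup_{\|h\|_{\mathsf V_\pm}\le1}\Big|\iint P_NG\,\bar h\Big|^2\Big)^{1/2}.
$$

The operators $\Theta$ and $\Xi$ are bounded in these norms. The quantities to be controlled are

$$
\mathcal M=\|v\|_S,\qquad \mathcal K=\|g\|_X+\|g\|_Z,\qquad \mathcal A=\|y\|_{L^4\mathcal H},\qquad \mathcal G=\varepsilon+\mathcal M^3.
$$

Our bootstrap assumption is

$$
\mathcal M+\mathcal K\le\eta, \tag{3.5}
$$

where $\eta$ is small and independent of $\varepsilon$. The definitions imply, for every $K$,

$$
\mathcal A+\|b_0\|_{L^4W^{1,4}}\lesssim\mathcal M,\qquad
\|\langle x\rangle^K\ell\|_{L^4H^2}\lesssim_K\mathcal A. \tag{3.6}
$$

## 4. Linear Theory

### 4.1. Estimates for the free equation

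We use the Strichartz estimate [St] and the local energy estimate

$$
\|e^{\pm it\langle D\rangle}f\|_4\lesssim\|f\|_{H^{1/2}},\qquad
\|\langle x\rangle^{-2}e^{\pm it\langle D\rangle}f\|_2\lesssim\|f\|_{L^2}. \tag{4.1}
$$

The second follows from Plancherel's theorem in time and the trace bound $\langle k\rangle k^{n-2}\|\hat h(k\,\cdot)\|_{L^2(\mathbb S^{n-1})}^2\lesssim\|h\|_{L^{2,2}}^2$.

Let $Q^\pm_\mu=\varphi_0((\tau\mp\langle\xi\rangle)/\mu)$. We recall the following consequences of (4.1) and the theory of the spaces $U^2$ and $V^2$ [HHK, Section 2]. The operators $Q_\mu^\pm$ are uniformly bounded on $\mathsf V_\pm$, and

$$
\|P_Nh\|_4\lesssim N^{1/2}\|h\|_{\mathsf V_\pm},\qquad
\|(1-Q_\mu^\pm)h\|_2\lesssim\mu^{-1/2}\|h\|_{\mathsf V_\pm}. \tag{4.2}
$$

For $G\in L^1L^2$, the integral $I_\pm G=\int_{-\infty}^te^{\pm i(t-t')\langle D\rangle}G(t')\,dt'$ satisfies

$$
\|I_\pm G\|_{\mathsf V_\pm}+\|\langle x\rangle^{-2}I_\pm G\|_2\lesssim\sup_{\|h\|_{\mathsf V_\pm}\le1}\Big|\iint G\bar h\Big|. \tag{4.3}
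$$

Indeed, the right side controls the $U^2$ norm by duality, and (4.1) extends to $U^2$ atoms.

**Lemma 4.1.** *We have $\|f\|_S\lesssim\|f\|_X$. For $G\in L^1L^2$,*

$$
\|L^{-1}G\|_X+\|L^{-1}G\|_Z+\|\hat G(\langle\xi\rangle,\xi)\|_{L^2_\xi}\lesssim\|G\|_Y, \tag{4.4}
$$

$$
\|G\|_Y\lesssim\|G\|_{L^1L^2},\qquad
\|G\|_Y^2\lesssim\sum_NN\|P_NG\|_{4/3}^2\lesssim\|G\|_{L^{4/3}W^{1,4/3}}^2, \tag{4.5}
$$

$$
\|L^{-1}G\|_X\lesssim\|G\|_{L^2L^{2,2}}. \tag{4.6}
$$

*Proof.* Note that $(\partial_t\pm i\langle D\rangle)L^{-1}=I_\pm$. All assertions except (4.6) follow from (4.2), (4.3) and the Littlewood–Paley characterization of weighted $L^2$ Sobolev spaces. The last term in (4.4) is bounded by testing against free waves. For (4.6), apply the dual of the second estimate in (4.1) on each interval of a partition, and sum the squares. ∎

Let $R_0(\tau)=(-\Delta+1-(\tau-i0)^2)^{-1}$ and $R(\tau)=(H+1-(\tau-i0)^2)^{-1}$. Then $L^{-1}$ is the multiplier $R_0(\tau)$ in time frequency.

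The limiting absorption principle [A] gives the following. On closed sets disjoint from $\pm\Lambda$, both resolvents are norm continuous and uniformly bounded from $L^{2,2}$ to $\langle x\rangle^2H^1$, and

$$
(I+R_0V)^{-1}=I-RV \tag{4.7}
$$

on $L^{2,-\sigma}$ for $\sigma\ge2$.

In three dimensions we need an improvement near the threshold. Put

$$
\|f\|_{Z'}=\||s|^{-(n-2)/4}\hat f\|_{L^2(|s|\le1/2;\mathcal H)}.
$$

For $n=2$ this is bounded by $\|f\|_Z$.

**Lemma 4.2.** *For $n=3$,*

$$
\|L^{-1}G\|_{Z'}\lesssim\min\{\|G\|_{L^1L^2},\|G\|_{4/3}\},\qquad
\|\mathsf KG\|_{Z'}\lesssim\|\langle x\rangle^{-2}G\|_{4/3}.
$$

*Proof.* For $0<s\le1/2$, the time Fourier transform of $e^{it\langle D\rangle}f$ has $\mathcal H$ norm at most $Ck\|\hat f(k\,\cdot)\|_{L^2(\mathbb S^2)}$. Here $s\simeq k^2$ and $d\tau\simeq k\,dk$. Together with (4.1), this bounds the time Fourier transforms of $e^{\pm it\langle D\rangle}f$ in $L^2((1+|s|^{-1/2})d\tau;\mathcal H)$ by $C\|f\|_{L^2}$.

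The weight belongs to $A_2$, so the Hilbert transform is bounded on this space. The estimate therefore survives multiplication by the indicator of a half-line in time. Minkowski's inequality gives the $L^1L^2$ bound.

The kernel of $R_0(\tau)$ is bounded by $(4\pi|x-x'|)^{-1}$. Thus $R_0(\tau):L^{4/3}\to L^{12}\subset\mathcal H$ uniformly. The $L^{4/3}$ bound follows from Minkowski's inequality and (S).

Finally, the kernel of $\mathsf K$ is $O(|x|^{-1}\langle x\rangle^{-K}\langle t\rangle^{-K})$ for all $K$. Young's inequality gives $\|\mathsf KG\|_{L^{4/3}\mathcal H}\lesssim\|\langle x\rangle^{-2}G\|_{4/3}$, and we apply (S). ∎

### 4.2. The resolvent equation at the threshold

The next lemma treats all types of threshold singularity together. It is a simple version of the finite rank inversion used in [JK, JN]. Write $q(f)=\int Vf\,dx$.

**Lemma 4.3.** *There are $\rho_0>0$ and a bounded projection $\Pi_1$ of $\mathcal H$ onto $E_1$ with the following property. For $0<|s|\le\rho_0$ there are operators $A(\tau),B(\tau)$ and a functional $A'(\tau)$ on $\mathcal H$ such that $f+R_0(\tau)Vf=h$ implies*

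$$
(I-\Pi_1)f=A(h-Bf),\qquad q(f)=A'(h-Bf). \tag{4.8}
$$

*For $j\le2$,*

$$
\|(s\partial_s)^jA\|\lesssim|s|^{-\frac{n-1}4},\qquad
\|(s\partial_s)^jA'\|\lesssim|s|^{-\frac{n-2}2},\qquad
\|(s\partial_s)^jB\|\lesssim|s|^{\frac78}. \tag{4.9}
$$

*Proof.* Let $\kappa=(1-(\tau-i0)^2)^{1/2}$ with $\operatorname{Re}\kappa\ge0$. The kernel of $R_0$ is $e^{-\kappa r}/(4\pi r)$ for $n=3$ and $K_0(\kappa r)/(2\pi)$ for $n=2$, where $r=|x-x'|$. Write it as $G_0(r)+c(\tau)+e(\tau,r)$, with

$$
G_0=\frac1{4\pi r},\quad c=-\frac\kappa{4\pi}\quad(n=3),\qquad
G_0=-\frac{\log r}{2\pi},\quad c=-\frac{\log(\kappa/2)+\gamma_E}{2\pi}\quad(n=2).
$$

Here $\gamma_E$ is Euler's constant. Taylor's formula and the asymptotics of $K_0$ give $|(s\partial_s)^je|\lesssim|s|^{7/8}\langle r\rangle^2$ for $j\le2$. The operator $B$ with kernel $e(\tau,|x-x'|)V(x')$ therefore satisfies (4.9), even in the Hilbert–Schmidt norm.

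For real $c$, put $M_cf=f+G_0Vf+c\,q(f)\mathbf 1$. This is a compact perturbation of the identity on $\mathcal H$. We claim that

$$
E_1=\{f:M_0f=0,\ q(f)=0\}.
$$

This follows from the expansion $G_0Vf=q(f)G_0(|x|)+O(|x|^{1-n})$ at infinity. For the inclusion from left to right, apply Liouville's theorem to the harmonic function $M_0f$.

If $M_{c_1}f_1=M_{c_2}f_2=0$, symmetry of $G_0$ gives $(c_1-c_2)q(f_1)q(f_2)=0$. Hence $\ker M_c=E_1$ for all but at most one $c$. Choose $c_0$ with this property. Since $M_{c_0}$ is Fredholm, there are a bounded projection $\Pi_1$ onto $E_1$ and a bounded operator $W$ with $WM_{c_0}=I-\Pi_1$.

The equation for $f$ now gives

$$
(I-\Pi_1)f+(c(\tau)-c_0)q(f)W\mathbf 1=W(h-Bf).
$$

Apply $q$, which vanishes on $E_1$. With $d(\tau)=1+(c(\tau)-c_0)q(W\mathbf 1)$, we obtain (4.8) for

$$
A'=d^{-1}\,q\circ W,\qquad A=W-(c(\tau)-c_0)(W\mathbf 1)A'.
$$

If $n=2$, then either $d=1$ or $|d|\simeq|\log|s||$. If $n=3$, then either $|d|\simeq1$ or $d$ is a nonzero multiple of $\kappa$. The remaining bounds in (4.9) follow in each case. ∎

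## 5. Bounds for the Good Part

### 5.1. The free quadratic interaction

Call $f\in L^4$ an *edge function* if its Fourier support lies in $\{|\xi|\le2\delta,\ ||\tau|-1|\le2\delta\}$. Write $\|f\|_*=\|f\|_4$ for edge functions and $\|f\|_*=\|f\|_X$ otherwise.

**Lemma 5.1.** *If $f_1,f_2$ decay rapidly in time with values in $H^1$, then*

$$
\|f_1f_2\|_Y+\|\Xi(f_1f_2)\|_{4/3}\lesssim\|f_1\|_*\|f_2\|_*.
$$

*Proof.* Consider $h_i\in\mathsf V_{\pm_i}$ at frequencies $N_i$, $i=1,2,3$. Set $M=\min N_i$ and $\mu=1/(100M)$. When $\xi_1+\xi_2+\xi_3=0$, the inequality $\langle\xi\rangle-|\xi|\ge1/(2\langle\xi\rangle)$ implies

$$
|\pm\langle\xi_1\rangle\pm\langle\xi_2\rangle\pm\langle\xi_3\rangle|\ge\frac1{2\min_i\langle\xi_i\rangle}\ge\frac1{6M}.
$$

Consequently $\iint\prod_iQ_\mu^{\pm_i}h_i=0$. Every remaining term of $\iint h_1h_2h_3$ contains a factor $(1-Q_\mu^{\pm_i})h_i$. Place it in $L^2$ and the other two factors in $L^4$. By (4.2),

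$$
\Big|\iint h_1h_2h_3\Big|\lesssim M^{1/2}\max_iN_i\prod_i\|h_i\|_{\mathsf V_{\pm_i}}. \tag{5.1}
$$

The positive or negative frequency half of an edge function may replace any $h_i$, with its $L^4$ norm on the right. In that case $M=1$, and $Q_\mu^{\pm_i}$ leaves this factor unchanged.

For $f_i\in X$, decompose $f_i=\sum_\pm\pm(2i\langle D\rangle)^{-1}(\partial_t\pm i\langle D\rangle)f_i$. The pieces at frequency $N$ have norms at most $N^{-1}c_{i,N}$, where $\|c_i\|_{\ell^2}\lesssim\|f_i\|_X$. An edge function has only the piece $N=1$.

For output frequency $N_3$, estimate (5.1) gives

$$
N_2^{-1/2}c_{1,N_1}c_{2,N_2}\quad(N_2\ll N_1\simeq N_3),\qquad
N_3^{1/2}N_1^{-1}c_{1,N_1}c_{2,N_2}\quad(N_3\lesssim N_1\simeq N_2),
$$

together with the symmetric case. Summation proves the $Y$ bound. The other bound follows by taking $h_3=\Xi h$ with $h\in L^4$. ∎

### 5.2. Flat–sharp decomposition

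**Proposition 5.2.** *Under (3.5),*

$$
\mathcal K\lesssim\varepsilon+\mathcal M^2,\qquad
\|G\|_Y+\|y^\flat\|_X+\|y^\flat\|_Z+\|y^\flat\|_{Z'}\lesssim\mathcal G.
$$

*Proof.* Write $G=\mathcal E+\beta v^3+G_1+G_2$, where

$$
G_1=a_\infty(g^2+2b_0g),\qquad G_2=2a_\infty\ell g+a_0(g^2+2bg).
$$

Lemma 5.1, Hölder's inequality and (3.6) give

$$
\|G_1\|_Y+\|\Xi G_1\|_{4/3}+\|\langle x\rangle^{-2}G_1\|_{4/3}+\|G_2\|_{L^{4/3}W^{1,4/3}}\lesssim(\mathcal M+\mathcal K)\mathcal K. \tag{5.2}
$$

In the last two terms, one factor $g$ is measured in $Z$. For $a_0g^2$ we choose the factor that carries the derivative.

Also $\|P_N(v^3)\|_{4/3}\lesssim\|v\|_4^2\sum_{N'\gtrsim N}\|P_{N'}v\|_4$. By (4.5),

$$
\|G\|_Y\lesssim\varepsilon+(\mathcal M+\mathcal K)\mathcal K+\mathcal M^3. \tag{5.3}
$$

Next write $ab^2=a_\infty b_0^2+G_{\rm loc}$, where $G_{\rm loc}=a_\infty\ell(\ell+2b_0)+a_0b^2$. Both terms have time frequencies in $J+J$, and

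$$
\|b_0^2\|_Y+\|G_{\rm loc}\|_{L^2L^{2,2}}\lesssim\mathcal M^2.
$$

Decompose $(1-\Theta)v=w^\flat+w^\sharp$, with

$$
w^\flat=L^{-1}(1-\Theta)(G+a_\infty b_0^2),\qquad
w^\sharp=L^{-1}(G_{\rm loc}-Vw^\flat-Vw^\sharp).
$$

By (4.4), $\|w^\flat\|_X+\|w^\flat\|_Z\lesssim\|G\|_Y+\mathcal M^2$. The time frequencies of both components stay a fixed distance from $\pm\Lambda$. Hence (4.7) gives

$$
\hat w^\sharp=R(\tau)(\hat G_{\rm loc}-V\hat w^\flat).
$$

Plancherel's theorem bounds $\|w^\sharp\|_Z$ by $C(\|G\|_Y+\mathcal M^2)$. Estimate (4.6) then gives the same bound for $\|w^\sharp\|_X$.

By (3.4) and (4.4), $\mathcal K\lesssim\|G\|_Y+\mathcal M^2$. Insert (5.3) and absorb the term $(\mathcal M+\mathcal K)\mathcal K$. This proves $\mathcal K\lesssim\varepsilon+\mathcal M^2$. The right sides of (5.2) and (5.3) are therefore $O(\mathcal G)$, and the $X$ and $Z$ bounds for $y^\flat$ follow from (4.4).

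For the $Z'$ bound when $n=3$, apply Lemma 4.2 to

$$
y^\flat=L^{-1}\Theta\mathcal E+L^{-1}\Theta(\beta v^3+G_2+\Xi G_1)+\mathsf K\Theta G_1. \qquad\blacksquare
$$

## 6. Bounds for the Bad Part

### 6.1. Local structure

Let $p_1(\xi)=p(\xi/2)$, and define

$$
\|f\|_{\mathcal B}=\|f\|_{\mathcal H}+\|\langle x\rangle^8(1-p_1)f\|_{H^2}.
$$

Since $(1-p_1)b_0=0$, we have $\|b\|_{L^4\mathcal B}\lesssim\mathcal A$. For $\psi\in E_\omega$,

$$
(1-p_1)\psi=-(1-p_1)(\langle D\rangle^2-\omega^2)^{-1}V\psi. \tag{6.1}
$$

The multiplier on the right is nonsingular, so $E_\omega\subset\mathcal B$.

For $\omega<1$, let $\Pi_\omega$ be the spectral projection onto $E_\omega$. It extends to $\mathcal H$. For small $\rho>0$ put

$$
y_\omega=\varphi_0\Big(\frac{\tau-\omega}\rho\Big)y,\qquad
z_\omega=\Pi_\omega y_\omega,\qquad z=2\operatorname{Re}\sum_{\omega\in\Lambda}z_\omega.
$$

Then $\|z_\omega\|_{L^4\mathcal B}\lesssim\mathcal A$, uniformly in $\rho$.

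We also need the dyadic pieces of the monopole moment $q(y)$. For $\mu^2\in\{1,\frac12,\frac14,\dots\}$ set

$$
q_\mu=\varphi(s/\mu^2)\,q(y),\qquad c_\mu=\mu^{(n-3)/2}\|q_\mu\|_{L^4_t}.
$$

**Proposition 6.1.** *Under (3.5), for all sufficiently small $\rho$,*

$$
\|y-z\|_{L^4\mathcal H}+\|b-z\|_{L^4\mathcal B}\le C\rho^{3/8}\mathcal A+C_\rho\mathcal G, \tag{6.2}
$$

*where $C$ is independent of $\rho$. Moreover, $\|(c_\mu)\|_{\ell^2}\lesssim\mathcal A+\mathcal G$.*

*Proof.* By (3.4), $\hat y+R_0V\hat y=\hat y^\flat$ for almost every $\tau$.

Away from $\pm\Lambda$, identity (4.7) bounds $y-2\operatorname{Re}\sum y_\omega$ in $L^2\mathcal H$ by $C_\rho\mathcal G$. Near $\omega<1$, the operator $(I-\Pi_\omega)R(\tau)$ is bounded, so the same estimate holds for $y_\omega-z_\omega$. All time frequencies here are bounded, so Bernstein's inequality gives the corresponding $L^4\mathcal H$ bounds.

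Near the threshold, Lemma 4.3 gives

$$
\hat y_1-\hat z_1=\varphi_0(s/\rho)\,(A\hat y^\flat-AB\hat y).
$$

By (S) and (4.9), the first term has $L^4\mathcal H$ norm at most $C\|y^\flat\|_{Z'}\lesssim\mathcal G$. The symbol $AB$ and its first two $s\partial_s$ derivatives are $O(|s|^{3/8})$. Applying (M) dyadically bounds the second term by $C\rho^{3/8}\mathcal A$. This proves (6.2) for $y-z$.

By (3.4), $\|y-b\|_4\lesssim\mathcal G$. It remains to estimate $(1-p_1)(b-z)$. We have $(1-p_1)b=-(1-p_1)\mathsf KVy$, and replacing $y$ by $z$ costs $C\|y-z\|_{L^4\mathcal H}$ in the required norm. On the time frequency support of $z_\omega$, the multiplier $(1-p_1)\mathsf K$ differs by $O(\rho)$ from the one in (6.1). By (M), the remaining error is $O(\rho\mathcal A)$. This completes (6.2).

Finally, the second identity in (4.8) gives, for small $\mu$,

$$
c_\mu\lesssim\mu^{-(n-2)/2}\|\hat y^\flat\|_{L^2(|s|\simeq\mu^2;\mathcal H)}+\mu^{3/4}\mathcal A.
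$$

We used Bernstein's inequality for the first term and (M) for the second. The finitely many other $c_\mu$ are $O(\mathcal A)$. Summing the squares proves the last assertion. ∎

### 6.2. The spatial tail

Let $b_0^+=\theta_+p\,y$, so that $b_0=2\operatorname{Re}b_0^+$.

**Proposition 6.2.** *Under (3.5), there is a decomposition $b_0^+=f-\sum_\lambda e_\lambda$ over dyadic $\lambda\le4\delta$, with $e_\lambda$ supported in $|\xi|\simeq\lambda$ and $|s|\le2\delta$, such that*

$$
\|f\|_X\lesssim\mathcal G,\qquad
\sum_\lambda\big(\|e_\lambda\|_4^2+\|e_\lambda\|_{L^\infty L^2}^2\big)\lesssim(\mathcal A+\mathcal G)^2,\qquad
\|e_\lambda\|_{L^4L^2}\le C_\lambda\mathcal A. \tag{6.3}
$$

*Each $e_\lambda$ is the convolution in time of $y$ with an integrable kernel that is independent of $T$ and has values in the bounded operators from $\mathcal H$ to $L^2$. In particular, $\|b_0\|_4\lesssim\mathcal A+\mathcal G$.*

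*Proof.* Put $U=Vy$. Then $b_0^+=\theta_+p\,y^\flat-\theta_+p\,L^{-1}U$. By (3.3) and (4.4),

$$
\|\hat U(\langle\xi\rangle,\xi)\|_{L^2_\xi}=\|\widehat{\Theta G}(\langle\xi\rangle,\xi)\|_{L^2_\xi}\lesssim\mathcal G. \tag{6.4}
$$

Let $p_\lambda=p\,\varphi(|\xi|/\lambda)$ and $\chi_\lambda=\chi_0(s/\lambda^2)$, where $\chi_0\in C_c^\infty(0,\infty)$ equals one on $[1/32,4]$. On the support of $\theta_+p_\lambda(1-\chi_\lambda)$,

$$
|\langle\xi\rangle^2-\tau^2|\simeq\lambda^2+|s|.
$$

Write $\vartheta=\xi/|\xi|$ and $U^{\rm sh}(\tau,\vartheta)=\hat U(\tau,k(\tau)\vartheta)$. We split

$$
\hat U=\chi_\lambda U^{\rm sh}
+\Big[\chi_\lambda(\hat U-U^{\rm sh})+(1-\chi_\lambda)(\hat U-\widehat{q(y)})\Big]
+(1-\chi_\lambda)\widehat{q(y)}.
$$

Applying $\theta_+p_\lambda L^{-1}$ to these three terms defines $f_\lambda$, $e'_\lambda$ and $e''_\lambda$. Set

$$
f=\theta_+p\,y^\flat-\sum_\lambda f_\lambda,\qquad e_\lambda=e'_\lambda+e''_\lambda.
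$$

*The shell term.* Polar coordinates and Plancherel's theorem show that, for every time interval $I$,

$$
\Big\|\int_Ie^{\mp it\langle\xi\rangle}p_\lambda(\xi)\phi(t,\vartheta)\,dt\Big\|_{L^2_\xi}
\lesssim\lambda^{(n-2)/2}\|\phi\|_{L^2(I\times\mathbb S^{n-1})}.
$$

Summing the squares over a partition gives

$$
\|f_\lambda\|_X\lesssim\lambda^{(n-2)/2}\|\chi_\lambda U^{\rm sh}\|_{L^2_{\tau,\vartheta}}
\lesssim\|\hat U(\langle\xi\rangle,\xi)\|_{L^2(|\xi|\simeq\lambda)}.
$$

The spatial frequency supports have bounded overlap. Hence (6.4) yields $\|f\|_X\lesssim\mathcal G$.

*The difference term.* We have $\hat e'_\lambda(\tau,\xi)=\int m_\lambda(\tau,\xi,x')\hat U(\tau,x')\,dx'$, where

$$
m_\lambda=\theta_+p_\lambda\,
\frac{\chi_\lambda(e^{-ix'\cdot\xi}-e^{-ik(\tau)x'\cdot\vartheta})+(1-\chi_\lambda)(e^{-ix'\cdot\xi}-1)}{|\xi|^2-k(\tau)^2},
$$

and $k(\tau)^2$ means $\tau^2-1$ for all $\tau$. The first quotient is a divided difference. With $\alpha=x'\cdot\vartheta$, it equals

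$$
\frac{-i\alpha}{|\xi|+k}\int_0^1e^{-i\alpha(k+r(|\xi|-k))}\,dr,
$$

and $k\simeq\lambda$ on the support of $\chi_\lambda$. It follows that

$$
|\partial_\tau^jm_\lambda|\lesssim\langle x'\rangle^3\lambda\,(\lambda^2+|s|)^{-1-j},\qquad j\le2.
$$

Apply (M) on $|s|\lesssim\lambda^2$ and on the larger dyadic intervals. Since $\|\langle x\rangle^3U\|_{L^4L^1}\lesssim\mathcal A$, Young's inequality gives

$$
\|e'_\lambda\|_{L^4L^2}\lesssim\lambda^{n/2-1}\mathcal A,\qquad
\|e'_\lambda\|_{L^\infty L^2}\lesssim\lambda^{(n-1)/2}\mathcal A.
$$

By Bernstein's inequality, $\|e'_\lambda\|_4\lesssim\lambda^{3n/4-1}\mathcal A\le\lambda^{1/2}\mathcal A$. These bounds give (6.3) for $e'_\lambda$.

*The monopole term.* The symbol acting on $q(y)$ has $j$th derivative $O((\lambda^2+|s|)^{-1-j})$. Therefore

$$
\|e''_\lambda\|_{L^4L^2}\lesssim\lambda^{n/2}\min\Big\{\frac{\mathcal A}{\lambda^2},\ \sum_\mu\frac{\|q_\mu\|_{L^4}}{\lambda^2+\mu^2}\Big\},\qquad
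\|e''_\lambda\|_{L^\infty L^2}\lesssim\sum_\mu\frac{\lambda^{n/2}\mu^{2-n/2}}{\lambda^2+\mu^2}\,c_\mu.
$$

Bernstein's inequality, with the first bound in the minimum when $n=3$ and the second when $n=2$, gives

$$
\|e''_\lambda\|_4\lesssim\lambda^{1/4}\mathcal A\quad(n=3),\qquad
\|e''_\lambda\|_4\lesssim\sum_\mu\frac{\lambda^{3/2}\mu^{1/2}}{\lambda^2+\mu^2}\,c_\mu\quad(n=2).
$$

Both matrices acting on $(c_\mu)$ are bounded by $\min(\lambda/\mu,\mu/\lambda)^{1/2}$. Schur's test and Proposition 6.1 prove (6.3).

The bound for $b_0$ follows from $\|f\|_4\lesssim\|f\|_X$ and the Littlewood–Paley inequality $\|\sum e_\lambda\|_4^2\lesssim\sum\|e_\lambda\|_4^2$. ∎

## 7. Fermi Golden Rule

### 7.1. The radiation map

Let $\Sigma=\Lambda+\Lambda$. Choose a compact neighborhood $I\subset(1,\infty)$ of $\Sigma$ on which $k(\tau)>17\delta$. With $p_2(\xi)=p(\xi/8)$, define a Hilbert space $\mathcal W$ by

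$$
\|h\|_{\mathcal W}^2=\|h\|_{L^{2,-8}}^2+\|(1-p_2)h\|_{L^{2,4}}^2.
$$

We have

$$
\|af_1f_2\|_{\mathcal W}\lesssim\|f_1\|_{\mathcal B}\|f_2\|_{\mathcal B}. \tag{7.1}
$$

Indeed, $\langle x\rangle^{-4}f_i\in L^2\cap L^\infty$, and $1-p_2$ annihilates $(p_1f_1)(p_1f_2)$. Every other term contains $a_0$ or a factor $(1-p_1)f_i$, and so belongs to $L^{2,4}$.

For $\tau\in I$, the multiplier $R_0(\tau)p_2$ has a Schwartz kernel. Thus $R_0(\tau)$ and $R(\tau)=(I-RV)R_0$ map $\mathcal W$ to $L^{2,-8}$, continuously in $\tau$. Put

$$
\gamma_\tau h=\hat h(k(\tau)\,\cdot)|_{\mathbb S^{n-1}},\qquad
\mathcal F_\tau h=\gamma_\tau(h-VR(\tau)h).
$$

The map $\mathcal F_\tau:\mathcal W\to L^2(\mathbb S^{n-1})$ is norm continuous on $I$. It is the distorted Fourier transform restricted to the sphere of radius $k(\tau)$.

**Lemma 7.1.** *Under (FGR), for all $\psi_\omega\in E_\omega$,*

$$
\sum_{\nu\in\Sigma}\Big\|\mathcal F_\nu\Big(a\sum_{\omega+\omega'=\nu}\psi_\omega\psi_{\omega'}\Big)\Big\|^2
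\gtrsim\sum_{\omega\in\Lambda}\|\psi_\omega\|_{\mathcal H}^4. \tag{7.2}
$$

*Proof.* Suppose $\mathcal F_{2\omega}h=0$, where $h=a\psi^2$ and $\psi\in E_\omega$. The function $h_1=h-VR(2\omega)h$ belongs to $L^2\cap\mathcal W$. Its Fourier transform is $C^1$ near the sphere $|\xi|=k(2\omega)$ and vanishes there. Hence $w=R_0(2\omega)h_1=R(2\omega)h$ belongs to $L^2$. It solves $(H+1-4\omega^2)w=h$, so (FGR) forces $\psi=0$.

Now take a nonzero family $(\psi_\omega)$, and let $\omega$ be the largest frequency with $\psi_\omega\ne0$. The inner sum for $\nu=2\omega$ is exactly $\psi_\omega^2$. The left side of (7.2) is therefore positive. Homogeneity and finite dimensionality give the inequality. ∎

### 7.2. The damping estimate

**Proposition 7.2.** *Under (3.5) and (FGR), we have $\mathcal A^2\lesssim\mathcal G$.*

*Proof.* Put $v^\flat=L^{-1}G$. By (3.3) and (4.7), for almost every $\tau\in I$,

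$$
V\hat v=V(I-RV)\hat v^\flat+VR\,\widehat{ab^2}.
$$

The second identity in (3.3) reads $\gamma_\tau(\hat G+\widehat{ab^2}-V\hat v)=0$. Consequently,

$$
\mathcal F_\tau\widehat{ab^2}(\tau)=\gamma_\tau V(I-RV)\hat v^\flat-\gamma_\tau\hat G.
$$

By (4.4) and Proposition 5.2, the right side is $O(\mathcal G)$ in $L^2(I\times\mathbb S^{n-1})$. Replace $b$ by $z$, using (7.1), (6.2) and Plancherel's theorem in $\mathcal W$. This gives

$$
\|\mathcal F_\tau\widehat{az^2}(\tau)\|_{L^2(I\times\mathbb S^{n-1})}
\le C\mathcal G+C\rho^{3/8}\mathcal A^2+C_\rho\mathcal A\mathcal G. \tag{7.3}
$$

Take $\rho$ so small that the $4\rho$-neighborhoods of the points of $\Sigma$ are disjoint and contained in $I$. In the neighborhood of $\nu$, the time Fourier transform of $z^2$ equals that of

$$
\sum_{\omega+\omega'=\nu}z_\omega z_{\omega'}.
$$

Norm continuity allows us to replace $\mathcal F_\tau$ there by $\mathcal F_\nu$. The error is $o(1)\mathcal A^2$ as $\rho\to0$, uniformly in $T$.

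Apply Plancherel's theorem once more, and then (7.2) at each time. We obtain

$$
\|z\|_{L^4\mathcal H}^2\le C\mathcal G+o(1)\mathcal A^2+C_\rho\mathcal A\mathcal G.
$$

Combining this with (6.2) gives

$$
\mathcal A^2\le o(1)\mathcal A^2+C_\rho(\mathcal G+\mathcal A\mathcal G+\mathcal G^2).
$$

Fix $\rho$ small enough to absorb the first term. Since $\mathcal A,\mathcal G\lesssim1$, the proposition follows. ∎

## 8. Conclusion of the Proofs

### 8.1. Proof of Theorem 1.1

By (3.6) and Propositions 5.2 and 6.2,

$$
\mathcal M\lesssim\|g\|_S+\|\ell\|_S+\|b_0\|_4\lesssim\varepsilon+\mathcal M^2+\mathcal A.
$$

Thus $\mathcal M\lesssim\varepsilon+\mathcal A$. Proposition 7.2 gives $\mathcal M^2\lesssim\varepsilon+\mathcal M^3$. For small $\eta$, we conclude that

$$
\mathcal M\lesssim\varepsilon^{1/2},\qquad \mathcal K\lesssim\varepsilon. \tag{8.1}
$$

The function $F-Vv$ depends continuously on $T$ in $L^1L^2$, as does

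$$
Lg=(1-\Theta)(F-Vv)+(1-\Xi)\Theta F.
$$

By Lemma 4.1, $\mathcal M$ and $\mathcal K$ are continuous in $T$ and are $O(\varepsilon)$ at $T=0$. For small $\varepsilon_0$, estimate (8.1) improves (3.5). It therefore holds for every $T$, which proves (1.3) for positive times.

If all $E_\omega$ vanish, then $z=0$, and (6.2) gives $\mathcal A\lesssim\mathcal G$. In that case $\mathcal M\lesssim\varepsilon$.

To prove scattering, let $T\to\infty$. Then $v$ converges to $\chi u$, and it remains bounded in the energy space by (3.1). The functions $b_0^+$, $\ell$ and $e_\lambda$ are obtained from $v$ by convolution in time with fixed integrable kernels. They converge at each time, together with their time derivatives, and so does $g=v-b$. By (6.3), $f=b_0^++\sum e_\lambda$ and its time derivative converge weakly at each time.

We keep the same notation for the limits. Lower semicontinuity preserves (3.6), (6.3) and (8.1), and

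$$
\chi u=(g+2\operatorname{Re}f)+\ell-2\operatorname{Re}\sum_\lambda e_\lambda.
$$

The term in parentheses has finite $X$ norm. Its two half-wave profiles have finite $2$-variation in $L^2$, and hence converge as $t\to+\infty$. This term is therefore asymptotic to a free solution in the energy space.

An $L^4_t$ function with values in a Hilbert space and with bounded time frequencies tends to zero as $t\to+\infty$, together with its time derivative. This applies to $\ell$ in $H^2$ and to each $e_\lambda$ in $L^2$. By the square summability of the $L^\infty L^2$ norms in (6.3), the same holds for $\sum e_\lambda$. Its spatial frequencies are bounded, so it tends to zero in the energy space.

This proves (1.4) as $t\to+\infty$. Time reversal completes the proof. ∎

### 8.2. Proof of Corollary 1.2

We restore the mass. Let $e=\omega^2-m^2\le0$ be the energy of a nontrivial space $E_\omega$. Neither $e$ nor this space depends on $m$. The wave number in (FGR) is $k=(3m^2+4e)^{1/2}>0$.

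By rotation invariance, a nonzero $\psi\in E_\omega$ is a finite sum $\sum_l R_l(r)Y_l(\vartheta)$. Here $Y_l$ is a spherical harmonic of degree $l$, and $R_l$ is a fixed regular radial solution. If $e=0$, only degrees $l\ge1$ occur.

Let $l$ be the largest degree present. The component of $\psi^2$ of degree $2l$ is $R_l^2\widetilde Y$, where $\widetilde Y$ is the corresponding component of $Y_l^2$. We claim that $\widetilde Y\ne0$. Otherwise $|x|^2$ divides the square of the harmonic polynomial $r^lY_l$. Since $|x|^2$ is square-free, it divides that polynomial itself, which is impossible.

Let $\phi(r,k)$ be the regular radial solution of angular degree $2l$ at energy $k^2$, normalized at the origin. It is $O(r^{-(n-1)/2})$ at infinity. Put

$$
I_l(k)=\int_0^\infty R_l(r)^2\phi(r,k)\,r^{n-1}\,dr.
$$

The integral converges absolutely. Suppose $(H-k^2)w=\psi^2$ with $w\in L^2$, so that $w\in H^2$. Test this equation against $\varphi_0(r/R)\phi\,\overline{\widetilde Y}$. The commutator term is $O(R^{-1/2})$, and hence $I_l(k)=0$.

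Only finitely many pairs $(e,l)$ occur. It therefore suffices to show that each $I_l$ is real analytic on $(0,\infty)$ and is not identically zero.

Outside the support of $V$, the function $\phi$ is a combination of the functions $r^{1-n/2}H^{(1,2)}_{2l+n/2-1}(kr)$, with coefficients analytic in $k>0$. If $e<0$, analyticity of $I_l$ follows from the exponential decay of $R_l$. If $e=0$, then $R_l$ is a multiple of $r^{2-n-l}$ there. Analyticity then follows by using $kr$ as the integration variable in the tail.

Suppose $I_l\equiv0$, and set $\psi_0=R_l(r)((x_1+ix_2)/r)^l$. By the radial eigenfunction expansion, $\psi_0^2$ is a finite sum of eigenfunctions of $H$ of angular degree $2l$.

If $e<0$, then $R_l^2$ is asymptotic to a nonzero multiple of $r^{1-n}e^{-2\sqrt{-e}\,r}$. The radial part of a nonzero sum of these eigenfunctions is instead asymptotic to a multiple of a pure power or of $r^{(1-n)/2}e^{-cr}$ with $c>0$. This is a contradiction.

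If $e=0$, then $R_l^2$ is a pure power for large $r$. Comparing asymptotics shows that all the negative energy terms in the sum vanish. Thus $H\psi_0=H(\psi_0^2)=0$, and

$$
\Delta(\psi_0^3)=3\psi_0\Delta(\psi_0^2)-3\psi_0^2\Delta\psi_0=0.
$$

Since $\psi_0$ tends to zero at infinity, Liouville's theorem gives $\psi_0=0$. This is again a contradiction.

Condition (FGR) therefore fails only on a discrete set of masses, and Theorem 1.1 applies. ∎
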